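\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}\newcommand{\fq}{\mathfrak q}\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bz}{\mathbf z}
\newcommand{\bx}{\mathbf x}\newcommand{\ba}{\mathbf a}\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\SL}{SL}
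\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Rigidity of time changes of zero entropy homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group, $\Gamma$ a lattice, and $\exp(t\xi)$ an ergodic flow of zero entropy on $G/\Gamma$. Call the flow splitting if, modulo the radical, the nilpotent part of $\xi$ vanishes or comes from an ideal $\fsl_2(\R)$ of $\Lie(G)$. We prove that if an integrable time change of an ergodic zero entropy homogeneous flow factors onto a nonsplitting one, then the time change is cohomologous to a constant. For unipotent flows the factor map is therefore affine up to flow translations.

This classifies these flows up to Kakutani equivalence. In dimension at least two the splitting flows are exactly the loosely Kronecker ones, and two nonsplitting flows are equivalent exactly when they are isomorphic after a linear rescaling of time. Nguyen and Wei had treated unipotent flows on linear algebraic groups whose generator lies in an $\fsl_2$-triple.
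\end{abstract}
\maketitle

\section{Introduction}

Measurable factor maps between ergodic unipotent flows are algebraic. This goes back to Ratner \cite{R82} for horocycle flows and is due to Witte \cite{W} for arbitrary connected Lie groups. We ask what remains true when the map only preserves orbits and their orientation, that is, under \textbf{Kakutani equivalence} \cite{Kat,ORW}.

Ratner showed that horocycle flows are \textbf{loosely Kronecker}, i.e.\ Kakutani equivalent to an irrational linear flow on $\T^2$, and that their Cartesian squares need not be \cite{R78,R79}. Kanigowski, Vinhage and Wei \cite{KVW} determined the loosely Kronecker unipotent flows on semisimple quotients. Lindenstrauss and Wei \cite{LW} proved that, in the absence of compact factors, all the others are rigid.

The most general result known to us is that of Nguyen and Wei \cite{NW}. They establish the same dichotomy on quotients of real linear algebraic groups, provided that both flows are \textbf{$\fsl_2$-induced}: the generator is a nonzero nilpotent element of a subalgebra $\fsl_2(\R)$. Here we remove both hypotheses, and we also pass from unipotent flows to all flows of zero entropy.

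\medskip

A \textbf{homogeneous flow} is the action of $\varphi_t=\exp(t\xi)$ on $X=G/\Gamma$ with its Haar probability measure $\mu$. Here $G$ is any connected Lie group, $\Gamma$ is a lattice and $\xi\in\fg=\Lie(G)$. The flow is \textbf{unipotent} if $\ad\xi$ is nilpotent, and \textbf{quasi-unipotent} if the eigenvalues of $\ad\xi$ are purely imaginary. The quasi-unipotent flows are the homogeneous flows of zero entropy.

A measurable map $\psi:X_1\to X_2$ is a \textbf{Kakutani factor map} with \textbf{time change} $\tau\in L^1(\mu_1)$, $\tau>0$, if it sends the normalization of $\tau\mu_1$ to $\mu_2$ and, for almost every $x$ and all $t$,
\[
\psi(\varphi^{(1)}_tx)=\varphi^{(2)}_{\omega(x,t)}\psi(x),\qquad \omega(x,t)=\int_0^t\tau(\varphi^{(1)}_sx)\,ds .
\]
It is a Kakutani equivalence if it is also invertible.

\begin{Definition}
Let $\fr$ be the radical of $\fg$, and let $\bar\xi_n$ be the nilpotent Jordan component of the image of $\xi$ in $\fg/\fr$. A quasi-unipotent flow is \textbf{splitting} if $\bar\xi_n$ is zero or lies in the image of an ideal of $\fg$ isomorphic to $\fsl_2(\R)$. Otherwise it is \textbf{nonsplitting}.
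\end{Definition}

Thus a unipotent flow is splitting when $\xi\in\fh\oplus\fr$, where $\fh$ is zero or an ideal $\fsl_2(\R)$. The only possible subalgebra $\fsl_2(\R)$ of $\fh\oplus\fr$ is $\fh$, so for $\fsl_2$-induced flows this is the notion of \cite{NW}.

\begin{Theorem}\label{main}
Let $(X_i,\mu_i,\varphi^{(i)}_t)$, $i=1,2$, be ergodic quasi-unipotent flows, the second nonsplitting. Let $\psi:X_1\to X_2$ be a Kakutani factor map with time change $\tau$, and put $\kappa=\int\tau\,d\mu_1$. Then there is a measurable $b:X_1\to\R$ with
\[
\omega(x,t)=\kappa t+b(x)-b(\varphi^{(1)}_tx).
\]
The map $\phi(x)=\varphi^{(2)}_{b(x)}\psi(x)$ is a measure preserving factor map from $\varphi^{(1)}_t$ to $\varphi^{(2)}_{\kappa t}$, and it is an isomorphism if $\psi$ is a Kakutani equivalence. If both flows are unipotent, then $\phi$ is affine.
\end{Theorem}

Affine means that, after dividing $G_i$ by the normal core of $\Gamma_i$, we have $\phi(g\Gamma_1)=\alpha(g)g_0\Gamma_2$ almost everywhere for a surjective homomorphism $\alpha$. The following nonsplitting flows are not covered by \cite{LW,NW}.
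\begin{itemize}[leftmargin=*]
\item The flow on $(\SL_2(\R)\ltimes\R^2)/(\SL_2(\Z)\ltimes\Z^2)$ generated by $\big(\big(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\big),\big(\begin{smallmatrix}0\\1\end{smallmatrix}\big)\big)$. This generator is the example given in \cite{NW} of one that lies in no $\fsl_2$-triple.
\item The product of a nontrivial unipotent flow $u_t$ on $\SL_3(\R)/\Gamma$ with a nontrivial ergodic nilflow.
\item The flow on $\SL_4(\R)/\Gamma$ generated by a non-semisimple matrix with eigenvalues $\pm i$.
\end{itemize}

\begin{Corollary}\label{LK}
An ergodic quasi-unipotent flow on a space of dimension at least two is loosely Kronecker exactly when it is splitting.
\end{Corollary}

\begin{Corollary}\label{dich}
Two ergodic quasi-unipotent flows on spaces of dimension at least two are Kakutani equivalent exactly when both are splitting, or $\varphi^{(1)}_t$ is isomorphic to $\varphi^{(2)}_{\kappa t}$ for some $\kappa>0$.
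\end{Corollary}

The constant $\kappa$, which is absent in the $\fsl_2$-induced case, is needed here. The products of the above $u_t$ with circle flows of different speeds have different eigenvalues, yet they are isomorphic after rescaling time. Zero entropy is also needed, since geodesic flows of hyperbolic surfaces are Bernoulli.

\subsection*{Main difficulties and overview of the arguments}
The proofs in \cite{LW,NW} end by renormalizing $\psi$ with the diagonal subgroup of an $\SL_2(\R)$, as in \cite{R86}. A general unipotent flow has no such subgroup. We argue by induction on the dimension of the source, and renormalize only once it has become semisimple.

We first replace the target by a quotient $Y$ with a unipotent flow $V=\{v_t\}$. We measure the distance between two $V$-orbits over a time $R$ by a submultiplicative gauge $|h|_R$. Almost no point of $Y$ is fixed by a nontrivial element of gauge at most $R^\sigma$, for large $R$. Thus orbits can be compared even when they are polynomially far apart.

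We then study $\psi$ along a Jordan chain in the center of the radical of the source. If a vector of the chain acts on the target through $V$ and a compact group, then the next vector acts through the normalizer of $V$. If we reach the end of every chain, $\psi$ descends to a smaller quotient. Otherwise some vector acts through a unipotent direction transverse to $V$, and the shear produced by the next vector detects the time change. Finitely many power savings then show that the time change is a coboundary.

For a semisimple source we prove an exponential bound on the cocycle of the diagonal flow between two visits to a good set. This makes the renormalization converge, with no spectral gap and no $\SL_2(\R)$-ergodic theorem.

We use no result of \cite{LW,NW}, but several ideas are borrowed.
\begin{itemize}[leftmargin=*]
\item Lemma~\ref{basic} is a version of the block and gap arguments of \cite{R79,KVW,LW}.
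\item Case I of Proposition~\ref{dioph} adapts the lattice counting and Remez estimates of \cite{LW}.
\item Passing from a subgroup to its normalizer is Witte's strategy for isomorphisms \cite{W}.
\item Removing directions with compact orbits before renormalizing is an idea of \cite{NW}.
\end{itemize}

\subsection*{Organization of the paper}
Section~\ref{S2} deduces the corollaries. Section~\ref{S3} introduces the gauges and proves the Basic Lemma. Sections~\ref{S4} and~\ref{S5} construct $Y$ and prove its Diophantine property. Section~\ref{S6} defines a class of maps suited to the induction. Sections~\ref{S7} and~\ref{S8} treat abelian normal subgroups and semisimple sources, and Section~\ref{S9} completes the proof.

\subsection*{Convention}
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ are independent of points, group elements and scales. The letter $A$ denotes exponents that depend only on the groups, lattices and representations involved; it may change from line to line. Exponents $A'$ may also depend on the map under study and on $\sigma$.

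\section{Proof of Corollary~\ref{LK} and Corollary~\ref{dich}}\label{S2}

We assume Theorem~\ref{main} and Lemmas~\ref{witte} and~\ref{model}.

\subsection{Splitting implies loosely Kronecker}
We use the following known facts. Ergodic linear flows on $\T^d$, $d\ge2$, are loosely Kronecker, and this class is closed under aperiodic factors and ergodic compact group extensions \cite{Kat,ORW}. An ergodic unipotent flow on a quotient of a linear semisimple group is loosely Kronecker if its generator is a nonzero element of an ideal $\fsl_2(\R)$ \cite[Theorem 1.1]{KVW}.

By Lemma~\ref{model} we may assume that the flow is unipotent, with $G$ simply connected and $\xi\in\fh\oplus\fr$. By Lemma~\ref{witte} the radical $G_r$ is nilpotent and meets $\Gamma$ in a lattice. The generator acts trivially on the successive quotients of the lower central series of $\fr$, and hence so does $G$, by Lemma~\ref{witte}(c). So $X$ is a tower of torus extensions of $G/G_r\Gamma$.

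If $\xi\notin\fr$, this base is a finite group extension of a quotient of the adjoint group of $\fg/\fr$, to which \cite{KVW} applies. If $\xi\in\fr$, the base is a point, and $X$ is a tower over a linear flow on a torus of dimension at least two. In both cases the flow is loosely Kronecker.

\subsection{The remaining implications}
By Theorem~\ref{main}, a nonsplitting loosely Kronecker flow would be isomorphic, up to rescaling, to the linear flows on $\T^2$ of slopes $\sqrt2$ and $\sqrt3$. Their eigenvalue groups are not homothetic, so this is impossible. This proves Corollary~\ref{LK}. Corollary~\ref{dich} follows from it and Theorem~\ref{main}. \qed

\section{Basic notions and the Basic Lemma}\label{S3}

\subsection{Polynomials}
Let $p$ be a polynomial of degree at most $d$ on a cube, with values in any normed space. On the unit cube, $\sup\|p\|$ is comparable to the largest coefficient. By scaling this gives Markov's inequality and polynomial growth on larger cubes. By \emph{Remez's inequality} \cite{BG}, the set where $\|p\|\le\epsilon\sup\|p\|$ has relative measure $\ll\epsilon^{1/d}$. The constants do not depend on the normed space.

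\subsection{Gauges}
Let $Q$ be an open subgroup of a real linear algebraic group, $\fq=\Lie(Q)$, $\Delta<Q$ a lattice and $Y=Q/\Delta$. Let $V=\{v_t=\exp(t\bv)\}$ be a nontrivial unipotent subgroup, with normalizer $N$ and centralizer $L$. Define $\chi:N\to\R^*$ by $\Ad(n)\bv=\chi(n)\bv$.

Fix a faithful rational representation $E$, with a Euclidean norm, that has $\fq$ as a direct summand and contains a unit vector $e_*$ with stabilizer $V$. It exists by Chevalley's theorem. For $R\ge1$ put
\[
\|e\|_R=\max_{|t|\le R}\|v_te\|\asymp\max_jR^j\|\bv^je\|,\qquad |h|_R=\max(\|h\|_R,\|h^{-1}\|_R),
\]
where $\|h\|_R$ is the operator norm of $h\in Q$. Note that $\|\bv e\|_R\ll R^{-1}\|e\|_R$. The map $\zeta\mapsto\zeta e_*$ embeds $\fq/\R\bv$ in $E$ equivariantly under $V$, so
\begin{equation}\label{emb}
\|\zeta e_*\|_R\asymp\max_{|t|\le R}\|\Ad(v_t)\zeta \bmod\R\bv\|\qquad(\zeta\in\fq).
\end{equation}
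Finally put $D_R(y,y')=\min\{|h|_R:y'=hy\}$. This is symmetric, and $D_R(y,y'')\le D_R(y,y')D_R(y',y'')$.

\begin{Lemma}\label{gauge}
\begin{enumerate}[label=(\alph*)]
\item $|h|_{R'}\ll(R/R'+R'/R)^A|h|_R$ and $|v_t|_R\ll(1+|t|/R)^A$.
\item $|n|_R\ll|n|_1^A$ for $n\in N$.
\item $|h|_T\ll(|h|_R+\|he_*\|_T)^A$ for $T\ge R$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is polynomial growth, and (b) follows from $\bv^jn=\chi(n)^{-j}n\bv^j$.

For (c), we first claim that for $\zeta\in\fq$, $e\in E$ and $S\geq1$,
\begin{equation}\label{op}
\|\zeta e\|_S\ll(\|\zeta\|/S+\|\zeta e_*\|_S)\|e\|_S.
\end{equation}
Write $\Ad(v_t)\zeta=\lambda(t)\bv+\zeta_t$, with $\zeta_t$ in a fixed complement of $\R\bv$. For $|t|\le S$ we have $\|\zeta_t\|\ll\|\zeta e_*\|_S$ by \eqref{emb}. The derivative of $\Ad(v_t)\zeta$ is $[\bv,\zeta_t]$, so $|\lambda(t)|\ll\|\zeta\|+S\|\zeta e_*\|_S$. Now $v_t\zeta e=(\lambda(t)\bv+\zeta_t)v_te$ gives \eqref{op}.

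Let $M=|h|_R+\|he_*\|_T$ and $\zeta=\Ad(h^{-1})\bv$, so that $\|\zeta\|\ll M$. Let $S\in[R,T]$ be minimal with $S\|\zeta e_*\|_S\ge1$, or let $S=T$ if there is no such value.

We claim $|h|_S\ll M^A$. This is clear if $S=R$. Otherwise $S\|\zeta e_*\|_S\le1$, so the nilpotent operator $S\zeta$ has norm $\ll M$ for $\|\cdot\|_S$, by \eqref{op}. Hence
\[
\|he\|_S=\max_{|t|\le S}\|h\exp(t\zeta)e\|\le M\max_{|t|\le S}\|\exp(t\zeta)e\|_S\ll M^A\|e\|_S.
\]
As $|\det h|\ge M^{-A}$, the inverse is bounded in the same way.

If $S<T$, then $1\le S\|h^{-1}\bv he_*\|_S\ll M^AS/T$. So $T/S\ll M^A$ in all cases, and (a) finishes the proof.
\end{proof}

\begin{Definition}
Fix $\sigma\in(0,1)$. Let $Y(R_0)$ be the set of $y$ such that, for every $R\ge R_0$, no $h\ne e$ with $|h|_R\le R^\sigma$ fixes $y$. Points of $\bigcup_{R_0}Y(R_0)$ are called \textbf{$\sigma$-Diophantine}.
\end{Definition}

By Lemma~\ref{gauge}(b), a $\sigma$-Diophantine point has trivial stabilizer in $N$, and its $N$-orbit consists of $\sigma/2$-Diophantine points.

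\begin{Lemma}\label{stab}
Let $y\in Y(R_0)$ and let $R_1\ge R_0$ be sufficiently large. If $D_R(y,y')\le R^{\sigma/4}$ for all $R\ge R_1$, then $y'=ny$ with $n\in N$ and $|n|_{R_1}=D_{R_1}(y,y')$.
\end{Lemma}
\begin{proof}
Let $h_R$ attain $D_R(y,y')$. The element $h_R^{-1}h_{2R}$ fixes $y$ and has gauge $\ll R^{\sigma/2}$ at scale $R$, so it is trivial. Thus $h_{2^kR_1}=n$ is independent of $k$. The polynomial $v_tne_*$ grows sublinearly, so it is constant. Hence $n\in N$.
\end{proof}

\subsection{Basic Lemma}
\begin{Lemma}\label{basic}
There is $\eta_0>0$, depending only on $\sigma$ and $E$, with the following property. Given a compact group $\bC\subset L$ and $M,R_0\ge1$, there is a neighborhood $\mathcal O$ of $e$ in $Q$ such that the following holds.

Let $0\le\eta\le\eta_0$, $T\ge1$, and $0\in I\subset[0,T]$ with $|I|\ge T/2$. For $t\in I$ let $y_t\in Y(R_0)$, $y'_t\in\mathcal Oy_t$ and $\omega(t)\in\R$. Assume that for all $t,t'\in I$:
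\begin{enumerate}[label=(\roman*)]
\item $y_{t'}\in v_{\omega(t')-\omega(t)}\bC y_t$ and $|\omega(t')-\omega(t)-(t'-t)|\le\frac12|t'-t|+M$;
\item $y'_{t'}=ny'_t$ for some $n\in N$ with $|n|_R\le MR^\eta$ for all $R\ge\max(1,|t'-t|)$.
\end{enumerate}
Then $D_T(y_0,y'_0)\ll T^{A\eta}$, with a constant depending on $\bC,M,R_0$.
\end{Lemma}
\begin{proof}
Let $\theta\in(0,1)$ be small in terms of $\sigma$, put $\eta_0=\theta/4$, and let $R_1\ge R_0$ be large. Until the last paragraph, implied constants do not depend on $R_1$. Take $\mathcal O=\{h:|h|_{R_1}\le2\}$, write $y_t=h_ty'_t$ with $h_t\in\mathcal O$, and put
\[
\ell(t)=\sup\{R:\|h_te_*\|_R\le4\}\ge R_1 .
\]
By Lemma~\ref{gauge}(c), $|h_t|_R\ll1$ for $R_1\le R\le\ell(t)$.

For $R=2^kR_1\le T$ let $I_R=\{t\in I:R\le\ell(t)<2R\}$ and $W=\min(R^{1+\theta},T)$. Take $t,t'\in I_R$ with $|t'-t|\le W$, and let $\nu$ and $n$ be the elements given by (i) and (ii). Then $\nu h_tn^{-1}h_{t'}^{-1}$ fixes $y_{t'}$ and has gauge $\ll R^{A\theta}$ at scale $R$. So it is trivial. With $p(s)=v_sh_te_*$ we obtain
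\[
\|p(\omega(t')-\omega(t))\|\ll\|h_{t'}ne_*\|\ll W^\eta .
\]

On the other hand, $\|p(0)\|\le2$ and $\|p\|$ exceeds $4$ on $[-2R,2R]$. By Markov's inequality its maximum on $[-2W,2W]$ is $\gg W/R$. By Remez's inequality, $\omega(t')-\omega(t)$ lies in a bounded number of intervals of total length $\ll W(RW^{\eta-1})^{1/d}$, where $d=\dim E$. By (i), the same bound holds for the measure of the set of such $t'$. Covering $[0,T]$ by intervals of length $W$ gives
\[
|I_R|\ll T\big(R^{-\theta/2}+RT^{\eta-1}\big)^{1/d}.
\]

If $R_1$ is large and $\delta>0$ is small, the sum over $R\le\delta T^{1-\eta}$ is less than $T/2$. So some $t\in I$ has $\ell(t)\ge\delta T^{1-\eta}$, and hence $|h_t|_T\ll T^{A\eta}$. Finally $D_T(y_0,y_t)\ll1$ and $D_T(y_0',y_t')\ll T^\eta$.
\end{proof}

\section{Structural properties of ergodic quasi-unipotent flows}\label{S4}

\begin{Lemma}\label{witte}
Let $u_t$ be an ergodic unipotent flow on $G/\Gamma$, with $G$ connected.
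\begin{enumerate}[label=(\alph*)]
\item $\Ad\Gamma$ is Zariski dense in $\Ad G$.
\item The radical of $G$ is nilpotent and meets $\Gamma$ in a lattice.
\item A representation $\rho:G\to\GL_n(\R)$ with $\rho(\Gamma)\subset\GL_n(\Z)$ and $\rho(u_t)\equiv1$ is trivial.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (b) is in \cite[Section 4C]{W}. For (a), the Zariski closure of $\Ad\Gamma$ is the stabilizer of a line $l$ in some representation. Recurrent points of a unipotent flow on projective space are fixed. So the continuous map $g\Gamma\mapsto gl$ is invariant under the flow, and hence constant. For (c), the map $G/\Gamma\to\GL_n(\R)/\GL_n(\Z)$ is invariant, and hence constant.
\end{proof}

The next lemma uses the classical semisimple splitting construction.

\begin{Lemma}\label{model}
Let $(X,\mu,\varphi_t)$ be an ergodic quasi-unipotent flow. It is a factor of an ergodic unipotent flow $u_t$ on a connected space $\hat X=\hat G/\hat\Gamma$, where $\hat G=\bC\hat G^\circ$ for a compact group $\bC$ centralizing $u_t$. On an invariant conull set, the fibers of $\hat X\to X$ are $\bC$-orbits. The flow $u_t$ is splitting if and only if $\varphi_t$ is.
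\end{Lemma}
\begin{proof}
Take $G$ simply connected. Let $\mathbf k$ be the semisimple part of the derivation $\ad\xi$, and let $\mathbf T\subset\Aut(G)$ be the closure of $\exp(\R\mathbf k)$. This torus fixes $\xi$. In $G^*=G\rtimes\mathbf T$ the element $\bu=\xi-\mathbf k$ is ad-nilpotent and commutes with $\mathbf T$. The flow $u_t=\exp(t\bu)$ on $G^*/\Gamma$ induces $\varphi_t$ on $\mathbf T\backslash G^*/\Gamma=X$.

Choose an ergodic component $\hat\mu$ of Haar measure that projects to $\mu$. By Ratner's measure classification \cite{R91}, $\hat\mu$ is carried by a single orbit $\hat X$ of $H$, the identity component of its stabilizer in $G^*$. Let $\bC$ be its stabilizer in $\mathbf T$, and $\hat G=\bC H$. Two $\hat\mu$-generic points in the same $\mathbf T$-orbit differ by an element of $\bC$. This gives the claim on fibers.

The algebras $\fg$ and $\Lie(G^*)$ have the same semisimple quotient and the same ideals $\fsl_2(\R)$, and $\bu$ projects to $\bar\xi_n$. So $\xi$ is splitting in $\fg$ if and only if $\bu$ is splitting in $\Lie(G^*)$.

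The set $\mathbf TH$ is a closed orbit of $\mathbf T\times H$ of positive measure, so $G^*=\mathbf TH=H\mathbf T$. Hence $\bu$ generates the same ideal in $\Lie(G^*)$ as in $\Lie(H)$. Finally, an ad-nilpotent element is splitting exactly when the derived series of the ideal it generates ends in $0$ or $\fsl_2(\R)$.
\end{proof}

\subsection*{The reduced target}
Suppose the flow is nonsplitting. We drop the hats, so that now $G=\bC G^\circ=G^\circ\Gamma$. Let $\fs=\fg/\fr$, and let $\fh\subset\fs$ be spanned by an $\fsl_2$-triple containing the image of $\bu$. Let $\ba$ be the semisimple element of the triple.

\emph{Case I: $\fh$ is not an ideal of $\fs$.} Put $\fr'=\fr$.

\emph{Case II: $\fh$ is an ideal of $\fs$.} Let $\fr'$ be the preimage in $\fr$ of the $\fs$-invariants of $\fr/[\fr,\fr]$. The lift of $\fh$ to a Levi subalgebra is not an ideal of $\fg$. So it acts nontrivially on $\fr$, and therefore on $\fr/[\fr,\fr]$ and on $\fr/\fr'$.

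In both cases $\fq=\fg/\fr'=\fs\ltimes\fb$, where $\fb=\fr/\fr'$ is abelian and has no $\fs$-invariants. Thus $\fq$ is perfect and has trivial center. Let $Q$, $\Delta$ and $v_t$ be the images of $G$, $\Gamma$ and $u_t$ in $\Aut(\fq)$. Then $Q$ is open in a real algebraic group.

The group $\Delta$ is a lattice. Indeed, $\fr'$ is rational for the lattice of the radical by Lemma~\ref{witte}, so we may divide by it. Let $Z$ be the discrete center of the resulting connected group. The connected group $\overline{Z\Gamma}^{\,\circ}$ normalizes $\Gamma\cap G^\circ$, and so centralizes it. By Lemma~\ref{witte}(a) it is trivial, so $\Delta$ is discrete.

We call $Y=Q/\Delta$ the \textbf{reduced target}. There is a $G$-equivariant map $\hat X\to Y$, and $\bC$ maps into $L$. We choose the representation $E$ to have $\fs=\fq/\fb$ as a further direct summand.

\section{A Diophantine condition}\label{S5}

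\begin{Proposition}\label{dioph}
There is $\sigma>0$ such that almost every point of the reduced target is $\sigma$-Diophantine.
\end{Proposition}

Write $Q=Q_1\ltimes\exp\fb$, where $Q_1$ is the stabilizer of the Levi subalgebra $\fs$. The group $\Delta$ meets $\exp\fb$ in a lattice $\exp\fb_\Z$ and projects to a lattice $\Delta_1<Q_1$. Let $\fd$ be the ideal of $\fs$ generated by $\fh$. It is $Q$-invariant because $\bC$ centralizes the flow. In Case II, let $\pi:\fb\to[\fh,\fb]$ be the projection along the $\fh$-invariants. It commutes with $Q_1$.

\begin{Lemma}\label{liou}
\begin{enumerate}[label=(\alph*)]
\item If $\gamma\in\Delta_1$ acts nontrivially on $\fs$, then $\|(\gamma-1)|_\fd\|\gg\|\gamma\|^{-A}$.
\item In Case II, $\|\pi\lambda\|\gg\|\lambda\|^{-A}$ for $0\ne\lambda\in\fb_\Z$, and $\|\pi(\gamma-1)|_\fb\|\gg\|\gamma\|^{-A}$ for $e\ne\gamma\in\Delta_1$.
\end{enumerate}
\end{Lemma}
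\begin{proof}
(a) We work in $\Aut(\fs)$. Its identity component is $S_c\times S_1\times\dots\times S_k$, where $S_c$ is compact and the lattice projects to an irreducible lattice in each $S_i$ \cite[Chapter V]{Rag}. The lattice meets $S_c$ trivially, since the intersection is finite and is normalized by a Zariski dense group. By ergodicity, $\fd$ contains a simple factor of each $\Lie(S_i)$.

First consider $\gamma$ in the identity component, with nontrivial projection to $S_i$. If $S_i$ is simple, the bound follows from discreteness. Otherwise the lattice in $S_i$ is arithmetic \cite[Chapter IX]{Mar}. On a finite index subgroup, the components of $\gamma$ in the simple factors of $S_i$ are then Galois conjugate matrices of algebraic integers, and the remaining conjugates are bounded. Taking the norm of a nonzero entry of $\gamma-1$ gives the bound.

So (a) holds on a normal subgroup $\Delta'$ of finite index. By Zariski density, some finite set $\{\gamma_i\}\subset\Delta'$ has trivial centralizer in $\Aut(\fs)$. For general $\gamma$, apply the bound to a nontrivial commutator $[\gamma,\gamma_i]\in\Delta'$.

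(b) By Zariski density, $\pi$ is a central idempotent of the semisimple algebra spanned by the action of $\Delta\cap Q^\circ$ on $\fb$. So it has algebraic entries in a basis of $\fb_\Z$. The span of $\fb_\Z\cap\ker\pi$ is $Q^\circ$-invariant, and $V$ acts trivially on it. By Lemma~\ref{witte}(c) it consists of $\fs$-invariants, so it is zero. Liouville's inequality now gives the first bound.

If $\gamma\in\Delta_1$ acts trivially on $\fb$, then it acts trivially on $\fd=\fh$, which is faithfully represented on $\fb$. Then $\gamma=e$ by (a). The second bound therefore follows by applying the first to $(\gamma-1)\lambda$, for $\lambda$ in a basis of $\fb_\Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dioph}]
Let $a_R=\exp(\frac12\log R\cdot\ba)$. On an isotypic $\fh$-module of highest weight $m$, a weight basis shows that
\begin{equation}\label{iso}
\|e\|_R\asymp R^{m/2}\|a_R^{-1}e\| .
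\end{equation}
Let $|g|_R\le R^\sigma$, let $g_1$ be the image of $g$ in $Q_1$, and put $g'=a_R^{-1}g_1a_R$. Let $\fs=\bigoplus\fs_m$ be the isotypic decomposition. By \eqref{iso}, the blocks $\fs_m\to\fs_{m'}$ of $g'^{\pm1}$ are $\ll R^{\sigma+(m-m')/2}$. The decomposition is orthogonal for the Killing form, for which $g'^{-1}$ is the adjoint of $g'$. So these blocks are in fact $\ll R^{\sigma-|m-m'|/2}$. In particular $\|g'^{\pm1}\|\ll R^{A\sigma}$ on $\fq$.

Let $\bar y$ be the image of $y$ in $Q_1/\Delta_1$. The function $\min\{\log\max\|h^{\pm1}\|:\bar y=h\Delta_1,\ h\in Q_1^\circ\}$ has bounded increments under $a_2^{-1}$. By the ergodic theorem and recurrence, it grows sublinearly along almost every orbit. So for almost every $y$ and all large dyadic $R$,
\begin{equation}\label{ht}
a_R^{-1}\bar y=h\Delta_1,\qquad h\in Q_1^\circ,\quad\|h^{\pm1}\|\le R^\sigma .
\end{equation}
Choose $h$ measurably in $\bar y$. If $g$ fixes $y$, then $g'=h\gamma h^{-1}$ with $\gamma\in\Delta_1$ and $\|\gamma^{\pm1}\|\ll R^{A\sigma}$. Norm balls have polynomial volume, so there are $\ll R^{A\sigma}$ such $\gamma$.

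We show that for each $\gamma$, the set of $y$ satisfying \eqref{ht} and fixed by a corresponding $g\ne e$ has measure $\ll R^{A\sigma-c}$, with $c>0$ independent of $\sigma$. For small $\sigma$ the Borel--Cantelli lemma then handles dyadic $R$. Halving $\sigma$ handles all $R$.

\emph{Case I.} Write $\fs_2=\fh\oplus\mathfrak m$ as $\fh$-modules. For $\zeta=\Ad(g)\bv$ we have $\|\zeta e_*\|_R=\|g\bv g^{-1}e_*\|_R\ll R^{2\sigma-1}$. By \eqref{emb} and \eqref{iso}, the $\mathfrak m$-component of $g'\bv=Ra_R^{-1}\zeta$ satisfies the same bound. Together with the block estimates this gives
\begin{equation}\label{near}
\|h\gamma h^{-1}\bv\bmod\fh\|\ll R^{2\sigma-1/2}.
\end{equation}
For $B\in\operatorname{End}(\fs)$ let $f_B(h)=hBh^{-1}\bv\bmod\fh$, $h\in Q^\circ$.

We claim that $f_B\equiv0$ forces $B$ to be scalar on $\fd$. The vector $B\bv$ lies in the largest subspace of $\fh$ that is invariant under the centralizer of $\bv$ in $\fs$. If this subspace were larger than $\R\bv$, it would contain $\ba$. But $\fh$ is not an ideal, so there is a highest weight vector $\bx\notin\fh$ of positive weight, and $[\bx,\ba]\notin\fh$. Thus $\bv$ is an eigenvector of $B$. By conjugation so is every vector of the connected set $Q^\circ\bv$, which spans $\fd$. This proves the claim.

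Fix a compact neighborhood $\mathcal B$ of $e$ in $Q^\circ$, and cover the $h$ in \eqref{ht} by $\ll R^{A\sigma}$ translates $\mathcal Bh_0$. By the claim, applied to $h_0\gamma h_0^{-1}$,
\[
\sup_{\mathcal Bh_0}\|f_\gamma\|\gg R^{-A\sigma}\min_{\lambda\in\R}\|(\gamma-\lambda)|_\fd\|\gg R^{-A\sigma}.
\]
For the last step, if $\|(\gamma-\lambda)|_\fd\|=\epsilon\le1$, then $|\lambda^2-\lambda|$ and $|\lambda^2-1|$ are $\ll\epsilon R^{A\sigma}$, because $\gamma$ preserves the bracket and the Killing form. So $|\lambda-1|\ll\epsilon R^{A\sigma}$, and Lemma~\ref{liou}(a) applies.

The $f_B$ lie in a fixed finite dimensional space of analytic functions. Such a space satisfies a Remez inequality on $\mathcal B$ with some positive exponent \cite[Proposition 3.4]{KM}. So \eqref{near} holds on a set of measure $\ll R^{A\sigma-c}$.

\emph{Case II.} Let $\Sigma=\{b\in\fb:|\exp(a_Rhb)|_R\le R^{2\sigma}\}$. The logarithm of a unipotent operator is a polynomial in it. So \eqref{emb} gives $\|a_Rhb\|_R\ll R^{A\sigma}$ for $b\in\Sigma$, and \eqref{iso} gives
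\[
\|b\|\ll R^{A\sigma},\qquad\|\pi b\|\ll R^{A\sigma-1/2}\qquad(b\in\Sigma).
\]
If $\gamma=e$, then $g=\exp(a_Rh\lambda)$ with $\lambda\in\fb_\Z\cap\Sigma$. By Lemma~\ref{liou}(b), $\lambda=0$ when $\sigma$ is small and $R$ is large.

Let $\gamma\ne e$. The fiber through $y$ consists of the points $\exp(a_Rhb)y$, with $b$ in a fixed fundamental domain for $\fb_\Z$. Suppose $y$ and such a point are fixed by elements $g$ and $\tilde g$ of gauge at most $R^\sigma$, both corresponding to $\gamma$. Then $\tilde gg^{-1}=\exp(a_Rh((1-\gamma)b+\lambda))$ for some $\lambda\in\fb_\Z$. So $(1-\gamma)b+\lambda\in\Sigma$.

There are $\ll R^{A\sigma}$ possible $\lambda$. For each of them, Lemma~\ref{liou}(b) confines $b$ to a set of measure $\ll R^{A\sigma-1/2}$. Integrating over $\bar y$ completes the proof.
\end{proof}

\section{Behavior of $\psi$ on close points}\label{S6}

In Sections~\ref{S6}--\ref{S8}, $u_t=\exp(t\bu)$ is an arbitrary ergodic unipotent flow on $(X=G/\Gamma,\mu)$, and $Y$ is as in Section~\ref{S3}.

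\subsection{Large sets}
A statement about $x$ and $gx$ holds \textbf{on large sets} if, for every $\delta>0$, there is a compact $K$ with $\mu(K)>1-\delta$ such that it holds whenever $x,gx\in K$. Implied constants may depend on $K$.

Fix one-parameter subgroups $g^1,\dots,g^n$ of $G$ and $\epsilon_0>0$. Let $K^*$ be the set of $x\in K$ with the following property: for all $T_1,\dots,T_n>0$, the points
\[
g^1_{t_1}x,\quad g^2_{t_2}g^1_{t_1}x,\quad\dots,\quad g^n_{t_n}\cdots g^1_{t_1}x
\]
all lie in $K$, except for a proportion at most $\epsilon_0$ of $(t_i)\in\prod[-T_i,T_i]$. Composing the $L^2$ maximal inequalities of the $n$ flows gives
\begin{equation}\label{max}
\mu(X\setminus K^*)\ll_{n}\epsilon_0^{-2}\mu(X\setminus K).
\end{equation}

We often use the following \emph{midpoint argument}. Suppose that each $x\in K$ is related in some way to $g_sx$ for $90\%$ of $s\in[-S,S]$. If $x,g_sx\in K$ and $|s|\le S/2$, then $x$ and $g_sx$ are related to a common point. In the same way, almost everywhere cocycle identities may be assumed to hold whenever both endpoints lie in a fixed conull set.

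\subsection{Admissible maps}
Let $\psi:X\to Y$ be measurable, with almost all values $\sigma$-Diophantine for some $\sigma$. If $\psi(gx)\in N\psi(x)$, let $\nu(x,g)$ be the unique element of $N$ with
\[
\psi(gx)=\nu(x,g)\psi(x).
\]
It satisfies the cocycle identity. Call $g$ \textbf{compatible} if $\nu(x,g)$ is defined for almost every $x$. We always choose large sets $K$ so that $\psi|_K$ is continuous and $\psi(K)\subset Y(R_0)$ for some $R_0$.

\begin{Definition}
Such a map $\psi$ is \textbf{admissible} if, for every $\epsilon>0$, on large sets $\nu(x,u_t)=v_\omega l$ with $|\omega-t|\le\epsilon|t|$, $l\in L$ and $|l|_1\ll1$. It is \textbf{straight} if moreover the distributions of $v_{-t}\nu(\cdot,u_t)$, $t\in\R$, form a tight family in $L$.
\end{Definition}

A \textbf{modification} of $\psi$ is a map $l(x)\psi(x)$ with $l:X\to L$ measurable. Modifications preserve admissibility, straightness and compatibility. On large sets they change $D_R$ by a bounded factor. We prove the following in Section~\ref{S9}.

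\begin{Theorem}\label{core}
Every admissible map is straight.
\end{Theorem}

We need Schmidt's theorem \cite{Sch}: \emph{a tight cocycle over an ergodic probability preserving flow, with values in a Lie group $J$, is cohomologous to a cocycle into a compact subgroup.} We recall the reason. By tightness and the mean ergodic theorem, the skew product has a nonzero invariant function in $L^2(X\times J)$. This is an equivariant map $X\to L^2(J)\setminus\{0\}$. The action of $J$ on this space is proper, so the map takes values in a single orbit, whose stabilizer is compact.

Apply this with $J=L/V$. After a modification there is a compact group $\bC\subset L$ such that, for every $\epsilon>0$, on large sets
\begin{equation}\label{om}
\nu(x,u_t)\in v_{\omega(x,t)}\bC,\qquad|\omega(x,t)-t|\le\epsilon|t|+O(1).
\end{equation}
We assume this from now on. Then $\omega$ is a real cocycle, and $\psi$ is straight exactly when $\omega(x,t)-t$ is tight. The points $y_t=\psi(u_tx)$, for $u_tx$ in a large set, satisfy hypothesis (i) of Lemma~\ref{basic}.

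\begin{Lemma}\label{local}
There is $\eta_1>0$ with the following property. Let $\psi_s:X\to Y$ tend to $\psi$ in measure as $s\to0$, and let $\psi_s(u_tx)=n_s(x,t)\psi_s(x)$ with $n_s\in N$. Suppose there are $M$ and sets $K_s$ of measure at least $0.9$ such that
\[
|n_s(x,t)|_R\le MR^{\eta_1}\quad\text{whenever }x,u_tx\in K_s\text{ and }R\ge\max(1,|t|).
\]
Then for small $s$ we have $\psi_s(x)\in N\psi(x)$ almost everywhere.
\end{Lemma}
\begin{proof}
Take a large set $K$ for \eqref{om}, and the corresponding $\mathcal O$ from Lemma~\ref{basic}. For small $s$, the set of $x\in K\cap K_s$ with $\psi_s(x)\in\mathcal O\psi(x)$ has measure greater than $1/2$. For almost every such $x$, the ergodic theorem and Lemma~\ref{basic} give $D_T(\psi(x),\psi_s(x))\ll T^{A\eta_1}$ for all large $T$. If $\eta_1$ is small, Lemma~\ref{stab} gives $\psi_s(x)\in N\psi(x)$. The set where this holds is invariant, and hence conull.
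\end{proof}

The next lemma uses the minimal cocycles of Mackey and Zimmer \cite{Z}.

\begin{Lemma}\label{mackey}
Let $W\supset\{u_t\}$ be a connected group of compatible elements, with $\nu(x,g)\in V\bC$ for $g\in W$. Let $g_r$ be a one-parameter group of compatible elements normalizing $W$. After a modification, and after replacing $\bC$ by a closed subgroup, there is $\zeta\in\Lie(N)$ centralized by $\bC$ with $\nu(x,g_r)\in V\bC\exp(r\zeta)$.
\end{Lemma}
\begin{proof}
We work modulo $V$. By the descending chain condition, we may assume that no $\bC$-valued modification puts $\nu|_W$ in a proper closed subgroup of $\bC$.

Fix $r$. For $g\in W$ we have
\[
\nu(gx,g_r)\,\nu(x,g)=\nu(g_rx,g_rgg_{-r})\,\nu(x,g_r).
\]
So the double coset $\bC\nu(x,g_r)\bC$ is invariant under the flow, and $\nu(x,g_r)=c_1(x)n_rc_2(x)$ with $n_r$ constant and $c_i(x)\in\bC$. The same identity gives $c_2(gx)\nu(x,g)c_2(x)^{-1}\in\bC\cap n_r^{-1}\bC n_r$. By minimality, $n_r$ normalizes $\bC$.

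Thus $r\mapsto n_r\bC$ is a measurable homomorphism, and hence a one-parameter subgroup. Lift its generator to $\Lie(N)$ and average over $\bC$.
\end{proof}

Finally, say that a one-parameter group $w_s\subset G$ has \textbf{exponent} $\gamma>0$ if, on large sets,
\[
D_R(\psi(x),\psi(w_sx))\ll1\qquad\text{for }R\ge1,\ |s|\le R^{-\gamma}.
\]
By Lemma~\ref{gauge}(a), it suffices to check this for large $R$ and $|s|\le\delta R^{-\gamma}$, where $\delta>0$ may depend on the set.

\section{Behavior of $\psi$ with respect to an abelian normal subgroup}\label{S7}

\begin{Proposition}\label{abelian}
Let $Z$ be a connected abelian normal subgroup of $G$, and let $\psi$ be admissible but not straight. Then every $z\in Z$ is compatible, and $\chi(\nu(x,z))$ is almost everywhere independent of $x$.
\end{Proposition}

Fix a Jordan chain $\bx_0,\dots,\bx_m\in\Lie(Z)$, with $[\bu,\bx_i]=\bx_{i-1}$ and $\bx_{-1}=0$. Let $\Lambda_j=\R\ltimes\R^{j+1}$ be the nilpotent group generated by $\bu,\bx_0,\dots,\bx_j$, acting on $X$ through $G$. Put $\Lambda_{-1}=\{u_t\}$ and
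\[
\Omega_j(T,S)=\Big\{u_t\exp\Big(\sum_{i\le j}r_i\bx_i\Big):|t|\le T,\ |r_i|\le ST^{j-i}\Big\}.
\]
Haar measure is Lebesgue measure in these coordinates. The automorphism $\bu\mapsto T\bu$, $\bx_i\mapsto ST^{j-i}\bx_i$ carries $\Omega_j(1,1)$ onto $\Omega_j(T,S)$.

\begin{Lemma}\label{connect}
There is $n=n(j)$ such that every $K$ has a subset $K^*$, with $\mu(X\setminus K^*)\ll\mu(X\setminus K)$, with the following property. If $T,S>0$, $g\in\Omega_j(T,S)$ and $x,gx\in K^*$, then $g$ is a product of $n$ elements of the form $u_t$, $|t|\le T$, or $\exp(r\bx_j)$, $|r|\le S$, such that all intermediate images of $x$ lie in $K$.
\end{Lemma}
\begin{proof}
The elements $\bu$ and $\bx_j$ generate $\Lie(\Lambda_j)$. So some alternating word in the two subgroups, with parameters in $(-1,1)$, is a submersion at some point. Concatenating such words and their inverses gives a word whose law, for uniform parameters, dominates a multiple of Haar measure on $\Omega\Omega$, where $\Omega=\Omega_j(1,1)$. By scaling, the same holds for all $T,S$.

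Take $K^*$ as in \eqref{max} for this word, with $\epsilon_0$ small. Then for more than half of $h\in\Omega_j(T,S)$, the element $h$ is represented by a path in $K$ starting at $gx$. For more than half, $hg$ is represented by a path in $K$ starting at $x$. Write $g=h^{-1}(hg)$ for an $h$ with both properties.
\end{proof}

Consider the following statements.
\begin{itemize}
\item[$(\mathrm S_j)$] Every element of $\Lambda_j$ is compatible.
\item[$(\mathrm K_j)$] After a modification, $\nu(x,g)\in V\bC$ for all $g\in\Lambda_j$, for some compact group $\bC\subset L$.
\end{itemize}
Statement $(\mathrm K_{-1})$ is \eqref{om}. Statement $(\mathrm S_0)$ follows from Lemma~\ref{local} applied to $\psi\circ\exp(s\bx_0)$. For $0\le j<m$ we show that
\begin{equation}\label{ind}
(\mathrm S_j)\text{ and }(\mathrm K_{j-1})\ \Longrightarrow\ \psi\text{ is straight, or }(\mathrm S_{j+1})\text{ and }(\mathrm K_j)\text{ hold}.
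\end{equation}
This proves Proposition~\ref{abelian}. Indeed, $\Lie(Z)$ is spanned by chains, and $(\mathrm K_{j-1})$ makes $\chi(\nu(x,\exp r\bx_j))$ invariant under the flow.

Assume $(\mathrm S_j)$ and $(\mathrm K_{j-1})$ for the rest of the section. Put $z_r=\exp(r\bx_j)$ and $w_s=\exp(s\bx_{j+1})$. The coordinates $t=t(g)$ and $r=r(g)=r_j$ are homomorphisms $\Lambda_j\to\R$. We have
\begin{equation}\label{conj}
w_su_tw_{-s}=u_t\exp\Big(s\sum_{k=1}^{j+1}\frac{(-t)^k}{k!}\bx_{j+1-k}\Big)\in\Omega_j(|t|,|st|).
\end{equation}
In particular, conjugation by $w_s$ sends $(t,r)$ to $(t,r-st)$.

\subsection{Polynomial growth}
\begin{Lemma}\label{growth}
\begin{enumerate}[label=(\alph*)]
\item The group $w_s$ has exponent $1$.
\item Suppose $w_s$ has exponent $\gamma\le1$, and let $\eta>0$ be small in terms of $\sigma$. Then on large sets $|\nu(x,g)|_R\ll R^{A\eta}$ for $g\in\Omega_j(R^{1+\eta},R^{1+\eta-\gamma})$ and $R\ge1$.
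\end{enumerate}
\end{Lemma}
\begin{proof}
(a) By measurability and the midpoint argument, $|\nu(x,z_r)|_1\ll1$ on large sets for $|r|\le1$. By \eqref{om} and Lemmas~\ref{gauge} and~\ref{connect}, $|\nu(x,g)|_R\ll1$ on large sets for $g\in\Omega_j(R,1)$. Let $K$ be such a set, let $x\in K^*$ for the word $w_su_t$, and let $T$ be large.

For $90\%$ of $s\in[-1/T,1/T]$, the set $I=\{t\in[0,T]:u_tx,w_su_tx\in K\}$ contains $0$ and has measure at least $T/2$. By \eqref{conj} and the continuity of $\psi|_K$, Lemma~\ref{basic} applies with $\eta=0$ to $y_t=\psi(u_tx)$ and $y'_t=\psi(w_su_tx)$. So $D_T(\psi(x),\psi(w_sx))\ll1$ for these $s$. The midpoint argument gives (a).

(b) We have $g\in\Omega_{j+1}(R'^{1+\eta},R'^{-\gamma})$ for every $R'\ge R$. By Lemma~\ref{connect}, on large sets $D_{R'}(\psi(x),\psi(gx))\ll R'^{A\eta}$ for all such $R'$. Now apply Lemma~\ref{stab}.
\end{proof}

Taking $\gamma=1$ and $R=(1+|r|)^{1/\eta}$ in (b), we obtain on large sets
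\begin{equation}\label{poly}
|\nu(x,z_r)|_1\ll(1+|r|)^{A'}.
\end{equation}
Lemma~\ref{mackey} gives $\nu(x,z_r)\in V\bC\exp(r\zeta)$. The eigenvalues of $\nu(x,z_r)$ and of $\exp(r\zeta)$ have the same moduli, as one sees on the quotients $\ker\bv^{i+1}/\ker\bv^i$. By \eqref{poly} these moduli equal $1$.

So $\zeta$ is the sum of an elliptic and a nilpotent Jordan component. Both lie in $\Lie(L)$ and commute with $\bC$. Enlarge $\bC$ by the torus generated by the first, and call the second $\bz$. Then $V$, $\bC$ and $\bz$ commute, and
\begin{equation}\label{form}
\nu(x,g)\in v_{F(x,g)}\exp(r(g)\bz)\,\bC\qquad(g\in\Lambda_j)
\end{equation}
for a real cocycle $F$ extending $\omega$. Implication \eqref{ind} follows from Lemmas~\ref{climb} and~\ref{shear} below.

\subsection{The case $\bz\in\R\bv$}
\begin{Lemma}\label{climb}
If $\bz\in\R\bv$, then $(\mathrm K_j)$ and $(\mathrm S_{j+1})$ hold.
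\end{Lemma}
\begin{proof}
Statement $(\mathrm K_j)$ is \eqref{form}. Fix a small $\eta>0$. We show that if $w_s$ has exponent $\gamma\le1$, then it has exponent $\gamma/(1+\eta)$.

Let $K$ be a large set for the exponent $\gamma$, for \eqref{om} and for Lemma~\ref{growth}(b). Let $x\in K^*$ and $T=R^{1+\eta}$, with $R$ large. For $90\%$ of $s\in[-R^{-\gamma},R^{-\gamma}]$, the set $I$ defined above contains $0$ and has measure at least $T/2$. For $t\in I$ write $\psi(u_tx)=h_t\psi(w_su_tx)$ with $|h_t|_R\ll1$. Put $n_t=\nu(w_sx,w_su_tw_{-s})\in V\bC$.

The element $\nu(x,u_t)h_0n_t^{-1}h_t^{-1}$ fixes $\psi(u_tx)$. By \eqref{conj} and Lemma~\ref{growth}(b), its gauge at scale $R$ is $\ll R^{A\eta}$. So it is trivial, and
\[
\|v_{\omega(x,t)}h_0e_*\|\ll\|h_tn_te_*\|\ll1\qquad(t\in I).
\]
A sublevel set of the polynomial $\omega\mapsto v_\omega h_0e_*$ is a bounded number of intervals. By \eqref{om}, one that contains $\omega(x,I)$ has measure $\gg T$ in $[-2T,2T]$. So $\|h_0e_*\|_T\ll1$ by Remez's inequality, and $|h_0|_T\ll1$ by Lemma~\ref{gauge}(c). The midpoint argument gives the improved exponent.

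Thus $w_s$ has every exponent $\gamma>0$. Lemma~\ref{growth}(b), with its two parameters equal and small, gives $|\nu(x,g)|_R\ll R^{\eta_1}$ on large sets for $g\in\Omega_j(R,R)$. By \eqref{conj}, Lemma~\ref{local} applies to $\psi\circ w_s$. So $w_s$ is compatible for small $s$, and hence for all $s$.
\end{proof}

\subsection{The case $\bz\notin\R\bv$}
Assume now that $\bz\notin\R\bv$. Put $c(x,g)=F(x,g)-t(g)$ and $\Omega^\beta_R=\Omega_j(R^\beta,R^{\beta-1})$ for $\beta>1$. Adding $\lambda\bv$ to $\bz$ subtracts $\lambda r(g)$ from $c$. Consider the statement
\begin{itemize}
\item[$(\mathrm H_\beta)$] After adding a suitable multiple of $\bv$ to $\bz$, on large sets $|c(x,g)|\ll R$ for $g\in\Omega_R^\beta$, $R\ge1$.
\end{itemize}

\begin{Lemma}\label{boot}
There is $\eta_2>0$ with the following property. Let $\beta>1$. Suppose that on large sets $c(x,g)=o(R^{\min(\beta,1+\eta_2)})$ as $R\to\infty$, uniformly in $x$ and in $g\in\Omega^\beta_R$. Then $(\mathrm H_{\beta'})$ holds for every irrational $\beta'\in(1,\beta)$.
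\end{Lemma}
\begin{proof}
Let $K$ be a large set for the hypothesis and for Lemma~\ref{growth}(a). Let $K_1=K^*$ for the coordinates of $\Lambda_j$, with $\epsilon_0$ small in terms of $j$ and $\beta$. Let $K_2=K_1^*$ for the flow $w_s$. Fix $x\in K_2$ and a large $R$, and put $T=R^\beta$. Choose $s\in[\frac1{2R},\frac1R]$ with $x'=w_sx\in K_1$.

For $g\in\Omega^\beta_R$ put $g'=w_sgw_{-s}$. Call $g$ \emph{good} if both $gx$ and $g'x'=w_sgx$ lie in $K$. The map $g\mapsto g'$ preserves measure and sends $\Omega_j(T',T'/R)$ into $\Omega_j(T',2T'/R)$. So for every $T'\le T$, at least half of $\Omega_j(T',T'/R)$ is good. For good $g$ write $\psi(g'x')=h_g\psi(gx)$ with $|h_g|_R\ll1$, and put $h=h_e$.

\smallskip
\emph{Step 1: all $h_g$ are transports of $h$.} Put $\tilde h_g=\nu(x',g')h\nu(x,g)^{-1}$. This element also sends $\psi(gx)$ to $\psi(g'x')$. By \eqref{form},
\[
\tilde h_g\in\bC\,v_{c(x',g')}\Theta(t,r)v_{-c(x,g)}\,\bC,\qquad
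\Theta(t,r)=v_t\exp((r-st)\bz)\,h\,\exp(-r\bz)v_{-t}.
\]
Both $\Theta$ and $\Theta^{-1}$ are polynomials of bounded degree. Let $T'\le T$ be maximal such that $|\Theta|_R\le R^{\sigma/2}$ for $|t|\le T'$, $|r|\le T'/R$.

For good $g\in\Omega_j(T',T'/R)$, the element $h_g^{-1}\tilde h_g$ fixes $\psi(gx)$ and has gauge $\ll R^{\sigma/2+A\eta_2}$. So $\tilde h_g=h_g$ if $\eta_2$ is small, and then $|\Theta(t,r)|_R\ll R^{A\eta_2}$. By Remez's inequality this bound holds on the whole rectangle, which forces $T'=T$. Hence
\begin{equation}\label{same}
\tilde h_g=h_g\ \text{ for all good }g,\qquad|\Theta(t,r)|_R\le R^{\sigma/2}\ \text{ for }|t|\le T,\ |r|\le T/R.
\end{equation}

\smallskip
\emph{Step 2: $c$ is nearly polynomial.} The last two nonzero vectors in the sequence $\bz^ie_*$ give $V$-fixed vectors $e_1,e_0$ with $\bz e_1=e_0\ne0$ and $\bz e_0=0$. Fix a linear form $\phi_0$ with $\phi_0(e_0)=1$. Define polynomials in two real variables by
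\[
p_i(F,r)=\phi_0\big(hv_F\exp(r\bz)h^{-1}e_i\big),\qquad q=s^{-1}\big(p_1-(r-sF)p_0\big).
\]
Let $g$ be good and $F=F(x,g)$. By \eqref{same},
\[
v_F\exp(r\bz)h^{-1}\exp(-(r-st)\bz)v_{-F(x',g')}\in\bC h_g^{-1}\bC .
\]
The right side has bounded gauge. Apply the left side to $e_0$ and $e_1$, and then apply $\phi_0\circ h$. We get $p_0=O(1)$ and $p_1-(r-st)p_0=O(1)$ at $(F,r)$. Therefore
\begin{equation}\label{rat}
p_0(F,r)=O(1),\qquad q(F,r)=(F-t)\,p_0(F,r)+O(R).
\end{equation}

Use the variables $\hat F=F/T$, $\hat t=t/T$, $\hat r=rR/T$. For good $g$ we have $\hat F=\hat t+o(1)$, and the points $(\hat t,\hat r)$ fill half of $[-1,1]^2$. By the inequalities of Markov and Remez, $p_0$ has bounded coefficients and $q/T$ has coefficients $o(1)$.

Since $p_0(0,0)=1$, the function $f=q/(Tp_0)$ is holomorphic and $o(1)$ on a complex bidisc about $0$ whose size is independent of $R$ and $x$. By contraction, the equation $\hat F=\hat t+f(\hat F,\hat r)$ has a bounded holomorphic solution $\hat F=\Phi(\hat t,\hat r)$ on a smaller fixed bidisc. By \eqref{rat}, $F(x,g)=T\Phi(\hat t,\hat r)+O(R)$ for good $g\in\Omega_R^{\beta'}$.

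On $\Omega^{\beta'}_R$ we have $|\hat t|,|\hat r|\le R^{\beta'-\beta}$. Replace $\Phi$ by its Taylor polynomial of degree $d'\ge\beta/(\beta-\beta')$. This gives a real polynomial $P_R(g)=P_R(t,r)$ of degree at most $d'$ such that
\begin{equation}\label{appr}
c(x,g)=P_R(g)+O(R)\quad\text{for all but a proportion $O(\epsilon_0)$ of }g\in\Omega^{\beta'}_R .
\end{equation}

\smallskip
\emph{Step 3: the polynomial is linear.} We compare scales as in the proof of Campanato's theorem. Give $t^ar^b$ the weight $a\beta'+b(\beta'-1)$. No weight equals $1$, since $\beta'$ is irrational.

By \eqref{appr} and Remez's inequality, $P_{2R}-P_R=O(R)$ on $\Omega_R^{\beta'}$. So a coefficient of weight $\rho$ changes by $O(R^{1-\rho})$. Along dyadic $R$, coefficients of weight $\rho>1$ therefore converge with error $O(R^{1-\rho})$, and the others are $O(R^{1-\rho})$. Hence \eqref{appr} holds for all large dyadic $R$ with a single polynomial $P^x$. Its monomials have weight greater than $1$, and its coefficients are measurable and bounded on $K_2$.

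Let $x,g_0x\in K_2$ with $g_0\in\Omega_R^{\beta'}$. The cocycle identity gives
\begin{equation}\label{add}
P^x(gg_0)-P^{g_0x}(g)=c(x,g_0)+O(R)
\end{equation}
for half of $g\in\Omega^{\beta'}_R$, and then for all such $g$ by Remez's inequality.

Fix $g_0=u_t$ and let $R\to\infty$. We see that along return times $t$ to $K_2$, the coefficients of $P^{u_tx}$ are given by polynomials in $t$. They are bounded, so by recurrence they are constant. By ergodicity, $P^x=P$ is almost everywhere constant on $K_2$.

Now \eqref{add} with $g=e$ gives $c(x,g_0)=P(g_0)+O(R)$. Every $g_0$ occurs here, as $\mu(K_2)>1/2$. So $P(gg_0)-P(g)-P(g_0)=O(R)$ for all $g,g_0\in\Omega^{\beta'}_R$. All monomials on the left have weight greater than $1$, so it vanishes, and $P$ is linear. By \eqref{om}, $P=\lambda r$. Any two large sets intersect, so $\lambda$ does not depend on $K$. This is $(\mathrm H_{\beta'})$.
\end{proof}

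\begin{Lemma}\label{shear}
If $\bz\notin\R\bv$, then $\psi$ is straight.
\end{Lemma}
\begin{proof}
By \eqref{om}, \eqref{poly} and Lemma~\ref{connect}, on large sets $c=o(R^\beta)+O(R^{A'(\beta-1)})$ on $\Omega^\beta_R$. Here we intersect the sets for a sequence $\epsilon\to0$. So Lemma~\ref{boot} gives $(\mathrm H_\beta)$ for some $\beta>1$.

For $\beta_1>\beta$ we have $\Omega_R^{\beta_1}\subset\Omega^\beta_{R'}$ with $R'=R^{(\beta_1-1)/(\beta-1)}$. So $(\mathrm H_\beta)$ implies the hypothesis of Lemma~\ref{boot} for $\beta_1$ whenever $\frac{\beta_1-1}{\beta-1}<\min(\beta_1,1+\eta_2)$. Hence the supremum of the $\beta$ satisfying $(\mathrm H_\beta)$ cannot be finite. For $\beta>2$, statement $(\mathrm H_\beta)$ makes $c(x,z_r)$ sublinear in $r$, which determines the multiple of $\bv$. So one choice of $\bz$ works for arbitrarily large $\beta$.

Apply \eqref{same} and Markov's inequality to $\Theta(t,st)=v_th\exp(-t(\bv+s\bz))$. For every such $\beta$ and every large $R$, we find $s\asymp1/R$ and $h\in Q$ with
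\[
\Ad(h^{-1})\bv=\bv+s\bz+O(s^{\beta-A}).
\]
The orbit $\Ad(Q)\bv$ is a locally closed analytic submanifold of $\fq$. The line $\bv+s\bz$ has contact of infinite order with it at $s=0$, and so lies in it near $s=0$. Thus there are $h_s\in Q$, tending to $e$ as $s\to0$, with $\Ad(h_s)(\bv+s\bz)=\bv$.

Put $\psi_s(x)=h_s\psi(w_{-s}x)$. By \eqref{conj} and \eqref{form}, $\psi_s(u_tx)=n_s(x,t)\psi_s(x)$, where
\[
n_s(x,t)\in v_t\cdot h_s\,v_{c_s(x,t)}\bC\,h_s^{-1}\subset L,\qquad c_s(x,t)=c(w_{-s}x,w_{-s}u_tw_s).
\]
By $(\mathrm H_\beta)$, $|c_s(x,t)|\ll(1+|t|)^{1/(\beta-1)}$ when $w_{-s}x$ and $w_{-s}u_tx$ lie in a large set, uniformly for $|s|\le1$. For $\beta$ large, Lemma~\ref{gauge}(b) shows that Lemma~\ref{local} applies. So for some $s\ne0$ we have $\psi_s(x)=n(x)\psi(x)$ with $n(x)\in N$, and
\begin{equation}\label{last}
n_s(x,t)=n(u_tx)\,\nu(x,u_t)\,n(x)^{-1}.
\end{equation}

Modulo $V$ the right side is tight. The element $\Ad(h_s)\bv$ is nilpotent and not in $\R\bv$, so it generates a closed copy of $\R$ in $N/V$. Therefore $c_s$ is tight. Now \eqref{last} shows that $\chi(n(u_tx))\,\omega(x,t)-t$ is tight. Since $\omega(x,t)/t\to1$ in measure, $\chi(n(x))=1$ almost everywhere. So $\omega(x,t)-t$ is tight.
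\end{proof}

\section{Renormalization}\label{S8}

\begin{Proposition}\label{renorm}
If $\bu$ belongs to an $\fsl_2$-triple in $\fg$, then every admissible map is straight.
\end{Proposition}
\begin{proof}
Let $a_p$ and $\hat u_s$ correspond to $\operatorname{diag}(e^p,e^{-p})$ and $\big(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\big)$. The matrix identities below hold in the universal cover of $\SL_2(\R)$ by continuity, and hence in $G$.

\emph{Step 1: $\hat u_s$ has exponent $1$.} If $|s|\le\delta/T$ and $0\le t\le T$, then $u_{t/(1-st)}\hat u_su_{-t}$ is within $O(\delta)$ of $e$. Let $x,\hat u_sx\in K^*$ for the flow $u_t$. For small $\delta$, Lemma~\ref{basic} applies with $\eta=0$ to $y_t=\psi(u_tx)$ and $y'_t=\psi(u_{t/(1-st)}\hat u_sx)$.

\emph{Step 2: an exponential bound.} For $p\ge0$ and $s>0$,
\[
u_{(e^p-1)/s}\,\hat u_su_t=\hat u_{s'}u_{t'}a_p,\qquad s'=se^{-p},\quad t'=e^{2p}\Big(t+\frac{1-e^{-p}}s\Big).
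\]
Let $R\ge1$, and let $(t,s)$ range over $[-R,R]\times[\frac1{2R},\frac1R]$. The map $(t,s)\mapsto(t',s')$ has constant Jacobian. Its image fills one twelfth of the box $|t'|\le3e^{2p}R$, $|s'|\le e^{-p}/R$.

Suppose $x,a_px\in K^*$ for the word $\hat u_su_t$, with $\epsilon_0=1/100$. Then for some $(t,s)$ all the points
\[
x,\quad u_tx,\quad\hat u_su_tx,\quad\hat u_{s'}u_{t'}a_px,\quad u_{t'}a_px,\quad a_px
\]
lie in $K$. By \eqref{om} and Step 1, $D_R(\psi(x),\psi(a_px))\ll e^{Ap}$ for every $R\ge1$. Apply Lemma~\ref{stab} with $R_1\asymp e^{4Ap/\sigma}$. We find that $a_p$ is compatible and that $|\nu(x,a_p)|_1\ll e^{A'p}$ on large sets.

By Lemma~\ref{mackey} we may write $\nu(x,a_p)\in v_{f_p(x)}\bC\exp(p\zeta)$, where $[\zeta,\bv]=\lambda\bv$. Then $|f_p(x)|\ll e^{A'p}$ on large sets. The relation $a_pu_t=u_{e^{2p}t}a_p$ gives
\begin{equation}\label{ren}
f_p(u_tx)+e^{\lambda p}\omega(x,t)=\omega(a_px,e^{2p}t)+f_p(x).
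\end{equation}
Dividing by $t$ and letting $t\to\infty$ shows that $\lambda=2$.

\emph{Step 3: convergence.} Put $b_p=e^{-2p}f_p$. The cocycle identity reads
\[
b_{p+p'}(x)-b_p(x)=e^{-2p}b_{p'}(a_px).
\]
Let $K$ be a large set for the bound on $f_p$. For almost every $x\in K$, the return times $p_i$ of $x$ to $K$ under $a_1$ have positive density, so $p_{i+1}-p_i=o(p_i)$. Hence
\[
|b_{p_{i+1}}(x)-b_{p_i}(x)|\ll e^{-2p_i+A'(p_{i+1}-p_i)}
\]
is summable, and $B(x)=\sup_i|b_{p_i}(x)|$ is finite. For every integer $p\ge0$,
\[
\mu\{|b_p|>M\}\le2\mu(X\setminus K)+\mu\{x\in K:B(x)>M\}.
\]
So the sequence $b_p$ is tight.

For fixed $t$, \eqref{om} gives $e^{-2p}\omega(a_px,e^{2p}t)\to t$ in measure as $p\to\infty$. By \eqref{ren}, $\omega(x,t)-t$ is the limit in measure of $b_p(x)-b_p(u_tx)$. It is therefore tight, uniformly in $t$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S9}

\begin{proof}[Proof of Theorem~\ref{core}]
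Take $G$ simply connected, and use induction on $\dim G$. If $\bu=0$, then $\nu(x,u_t)=e$, so there is no admissible map. If $G$ is semisimple and $\bu\ne0$, apply the Jacobson--Morozov theorem and Proposition~\ref{renorm}.

Otherwise let $Z$ be the center of the radical. By Lemma~\ref{witte}(b), it is a nontrivial vector group that meets $\Gamma$ in a lattice. So the fibers of $\pi:X\to\bar X=G/Z\Gamma$ are tori. Suppose that $\psi$ is admissible but not straight.

By Proposition~\ref{abelian}, $z\mapsto\chi(\nu(x,z))$ is a measurable homomorphism $Z\to\R^*$ independent of $x$. It is trivial on the stabilizer of almost every $x$, which is a lattice. So it is trivial, and $\nu(x,z)\in L$.

Thus there is a conull set $X_0$ on which $\psi$ is Diophantine and maps each fiber of $\pi$ into one $L$-orbit. Choose a measurable section $\varsigma:\bar X\to X_0$, defined almost everywhere, and put $\bar\psi=\psi\circ\varsigma$. Then $\bar\psi\circ\pi$ is a modification of $\psi$, so it is admissible.

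Let $K$ be a large set for $\bar\psi\circ\pi$. Let $\bar K$ consist of the points of $\bar X$ whose fiber has more than half of its measure in $K$. If $\bar x,u_t\bar x\in\bar K$, then some $x$ above $\bar x$ satisfies $x,u_tx\in K$. So $\bar\psi$ is admissible. By induction it is straight, and hence so is $\psi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Rescale the first flow so that $\kappa=1$. Let $\pi_i:\hat X_i\to X_i$ be given by Lemma~\ref{model}, and let $\pi_Y:\hat X_2\to Y$ be the map to the reduced target. By Proposition~\ref{dioph} we can choose a measurable section $\varsigma$ of $\pi_2$, with values in the conull set of Lemma~\ref{model}, such that $\pi_Y\circ\varsigma$ is almost everywhere $\sigma$-Diophantine. Put $\Psi=\pi_Y\circ\varsigma\circ\psi\circ\pi_1$. Then
\[
\Psi(u_tx)\in v_{\omega(\pi_1x,t)}\,\bC\,\Psi(x),
\]
where $\bC\subset L$ is the image of the compact group of Lemma~\ref{model}.

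By the ergodic theorem and Egorov's theorem, $\Psi$ is admissible. By Theorem~\ref{core}, the real cocycle $\omega(x,t)-t$ on $X_1$ is tight. By Schmidt's theorem it equals $b(x)-b(\varphi^{(1)}_tx)$ for a measurable $b$. After changing $b$ on a null set, this holds for all $t$ on an invariant conull set.

The map $\phi=\varphi^{(2)}_b\psi$ therefore intertwines the two flows. The invariant measure $\phi_*\mu_1$ is carried by the $\mu_2$-generic points, so it equals $\mu_2$. If $\psi$ is invertible, then $\phi$ sends distinct orbits to distinct orbits and is injective on each, so it is an isomorphism. Finally, factor maps between ergodic unipotent flows are affine by \cite[Theorem 2.1$'$]{W}.
\end{proof}

\begin{thebibliography}{KVW}
\bibitem[BG]{BG} Yu.~Brudnyi and M.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. \textbf{7} (1973).
\bibitem[KVW]{KVW} A.~Kanigowski, K.~Vinhage and D.~Wei, \emph{Kakutani equivalence of unipotent flows}, Duke Math. J. \textbf{170} (2021); arXiv:1805.01501.
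\bibitem[Kat]{Kat} A.~Katok, \emph{Monotone equivalence in ergodic theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977).
\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998).
\bibitem[LW]{LW} E.~Lindenstrauss and D.~Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.
\bibitem[Mar]{Mar} G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[NW]{NW} H.-H.~Nguyen and D.~Wei, \emph{Rigidity of time changes of $\fsl_2$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.
\bibitem[ORW]{ORW} D.~Ornstein, D.~Rudolph and B.~Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. \textbf{37} (1982), no.~262.
\bibitem[Rag]{Rag} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
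\bibitem[R78]{R78} M.~Ratner, \emph{Horocycle flows are loosely Bernoulli}, Israel J. Math. \textbf{31} (1978).
\bibitem[R79]{R79} M.~Ratner, \emph{The Cartesian square of the horocycle flow is not loosely Bernoulli}, Israel J. Math. \textbf{34} (1979).
\bibitem[R82]{R82} M.~Ratner, \emph{Rigidity of horocycle flows}, Ann. of Math. \textbf{115} (1982).
\bibitem[R86]{R86} M.~Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. \textbf{156} (1986).
\bibitem[R91]{R91} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991).
\bibitem[Sch]{Sch} K.~Schmidt, \emph{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems \textbf{1} (1981).
\bibitem[W]{W} D.~Witte, \emph{Zero-entropy affine maps on homogeneous spaces}, Amer. J. Math. \textbf{109} (1987).
\bibitem[Z]{Z} R.~Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. \textbf{20} (1976).
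\end{thebibliography}
\end{document}
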